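\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\KL}{KL}

\title{Spectral gap in $\mathcal O(n)$-models with many components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spectral gap of the Langevin dynamics for $\mathcal O(n)$-models with an arbitrary coupling matrix, for large $n$ and uniformly in the number $N$ of spins. In the worst magnetic field, the gap converges to the mass of a Gaussian model. Asymptotically in $n$, it remains open exactly up to the tree threshold for ferromagnets of bounded degree. At zero field, we reach the critical temperature of the $n$-component Sherrington--Kirkpatrick model. The proofs combine a one-step renormalization with a semiclassical analysis of auxiliary Schr\"odinger operators in which $n$ is the large parameter.
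\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{$\mathcal O(n)$-model}
Let $J$ be a real symmetric $N\times N$ matrix with zero diagonal, and let $h_1,\dots,h_N\in\RR^n$ be magnetic fields. We consider spins $\sigma_x$ on the sphere of radius $\sqrt n$ in $\RR^n$, with Gibbs measure
\begin{equation}\label{eq:gibbs}
d\mu_{J,h}\propto\exp\Big(\tfrac12\sum_{x,y}J_{xy}\,\sigma_x\cdot\sigma_y+\sum_xh_x\cdot\sigma_x\Big)\prod_xdS(\sigma_x).
\end{equation}
This is the model of unit spins with couplings $nJ$. In particular, the critical point $\beta=n$ of the mean-field model corresponds to $J_{xy}=1/N$. The spectral gap of the Langevin dynamics is
\[
\lambda(J,h):=\inf_f\frac{\cE(f)}{\Var_{\mu_{J,h}}(f)},\qquad \cE(f):=\sum_x\int|\nabla_xf|^2\,d\mu_{J,h}.
\]
Our question is for which $J$ this gap is bounded below independently of $N$.

\subsection{State of the art and motivation}
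For the Ising model, $n=1$, the gap of the Glauber dynamics is known to remain open in the whole high-temperature phase in three basic settings: ferromagnets of bounded degree below the tree threshold \cite{MS}, ferromagnets with bounded susceptibility \cite{BD}, and, recently, the Sherrington--Kirkpatrick (SK) model \cite{OAI}.

For vector spins, Becker and Menegaki \cite{BM} found the order of the gap on the complete graph at and below the critical temperature. For general $J$ there are sufficient conditions. Bauerschmidt and Bodineau \cite{BB} proved a uniform log-Sobolev inequality when $\lambda_{\max}(J)-\lmin(J)<1$, and Anari, Koehler and Vuong \cite{AKV} enlarged this range by a constant factor. Leake and Li \cite{LL} proved a gap of optimal order for the heat-bath dynamics when $\max_x\sum_y|J_{xy}|<1$. A spectral criterion with extensions to general spin systems is given in \cite{GSZ}; for the Ising SK model it reaches half of the critical inverse temperature. On graphs of fixed degree and for spin glasses, these conditions miss the expected transition by a constant factor, even as $n\to\infty$. We remove this factor for large $n$.

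We build on the strategy of \cite{BM}, which couples the one-step renormalization of \cite{BB} with a semiclassical study of a Schr\"odinger operator. There, $N$ is the semiclassical parameter and $n$ is fixed. Here $n$ is the semiclassical parameter and $N$ is arbitrary, so that no reduction to bounded dimension is available. Instead, we bound the gap by the lowest eigenvalue of an $N\times N$ matrix whose diagonal is given by ground state energies of scalar Schr\"odinger operators. An uncertainty principle constrains this matrix. Renormalization turns a bound on the gap into a log-Sobolev inequality, and this inequality determines the ground state energies up to $\mathcal O(1/n)$. The result is a better bound on the gap, and the argument closes by continuity in the temperature.

\begin{defi}[Mass]
A matrix $S=D-J$, with $D$ diagonal, is \emph{admissible} for $J$ if $S\succ0$ and $(S^{-1})_{xx}\le1$ for all $x$. We set
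\[
m(J):=\inf\{\lmin(S):\ S\text{ admissible for }J\}.
\]
\end{defi}

The admissible matrices are the precision matrices of Gaussian fields with couplings $J$ and variances at most one. Such fields have long been known to describe the equilibrium state for $n\to\infty$ \cite{St,KT,Kn,Ku}. Our first result is a dynamical counterpart that is uniform over all couplings of bounded norm.

\begin{theo}[Spectral gap--Arbitrary couplings and fields]\label{theo:1}
There is an absolute constant $C$ with the following property. Let $K\ge1$, $\eps\in(0,1)$ and $n\ge e^{CK/\eps}$. For every $N$ and every $J$ with $\|J\|\le K$:
\begin{itemize}
\item The spectral gap satisfies
\[
\Big|\inf_h\lambda(J,h)-m(J)\Big|\le\eps.
\]
\item If $m(J)\ge\eps$, then for every $h$ the measure $\mu_{J,h}$ satisfies $\operatorname{LSI}(e^{-CK/\eps})$ and $\operatorname{AT}(e^{CK/\eps})$.
\end{itemize}
\end{theo}

The log-Sobolev inequality (LSI) and approximate tensorization (AT) are recalled in Definition \ref{def:lsi}. We always have $m(J)\ge1-\lambda_{\max}(J)$, so for large $n$ the negative part of the spectrum only needs to be bounded.

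For ferromagnets we can evaluate $m(J)$. Let $\psi(b)\in[0,1)$ be the solution of $\psi/(1-\psi^2)=b$.

\begin{theo}[Spectral gap--Ferromagnetic models]\label{theo:2}
Let all $J_{xy}\ge0$.
\begin{itemize}
\item We have $m(J)=\lmin(S_*)$, where $S_*$ is the unique admissible matrix with $(S_*^{-1})_{xx}=1$ for all $x$. Under the assumptions of Theorem \ref{theo:1}, also $|\lambda(J,0)-m(J)|\le\eps$.
\item Let $\Delta\ge3$. Over all graphs of maximal degree at most $\Delta$ with couplings in $[0,b]$,
\[
\inf m(J)=\frac{\big(1-(\Delta-1)\psi(b)\big)_+}{1+\psi(b)}.
\]
In particular, if $b<b_\Delta:=\frac{\Delta-1}{\Delta(\Delta-2)}$ and $n\ge n_0(b,\Delta)$, all these models satisfy an LSI uniformly in $N$ and $h$.
\end{itemize}
\end{theo}

The number $b_\Delta$ is the limit as $n\to\infty$ of the threshold for a robust phase transition on the $\Delta$-regular tree \cite{PS}. On cubic graphs $b_3=2/3$, whereas the row-sum condition requires $b<1/3$.

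In the $n$-component SK model, the couplings $(J_{xy})_{x<y}$ are independent centered Gaussians of variance $b^2/N$. The predicted spin glass transition is at $b=1$ \cite{AJKT}. The condition of \cite{BB} covers $b<1/4$, and the bound $m(J)\ge1-\lambda_{\max}(J)$ covers $b<1/2$. A separate argument at zero field gives the full range.

\begin{theo}[Spectral gap--Sherrington--Kirkpatrick model]\label{theo:3}
With probability tending to one as $N\to\infty$, for fixed $b$ and $n$:
\begin{itemize}
\item If $b<1$ and $n\ge C(1-b)^{-48}$, then $\lambda(J,0)\ge\frac12(1-b)^2$.
\item If $b>0$, $\eps>0$ and $n\ge n_0(b,\eps)$, then $|\lambda(J,0)-(1-b)_+^2|\le\eps$.
\end{itemize}
\end{theo}

All three results are asymptotic in $n$. For a fixed $n$ they leave open a window around the threshold, which shrinks as $n$ grows, and they say nothing about $n=2,3$. Beyond the threshold we show that the gap is small for large $n$, but we do not determine its decay in $N$.

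\subsection{Organization of the article}
\begin{itemize}
\item Section \ref{sec:model} collects identities for the model and properties of the mass.
\item Section \ref{sec:ren} contains the renormalization step, the reduction to Schr\"odinger operators and the uncertainty principle.
\item Sections \ref{sec:gen}, \ref{sec:ferro} and \ref{sec:SK} prove Theorems \ref{theo:1}, \ref{theo:2} and \ref{theo:3}.
\item The appendices treat a single spin in a field and the random matrix estimates.
\end{itemize}

\smallskip\noindent\textbf{Notation.}
The letter $C$ denotes absolute constants. Throughout, $n\ge16$, $\tau:=n^{-1/2}$, $K\ge1$ and $\|J\|\le K$ in operator norm. We write $(e_a)$ for the standard basis of $\RR^n$ and $(\delta_x)$ for that of $\RR^N$. Scalars are identified with multiples of the identity, and $D_x$ is the $x$-th entry of a diagonal matrix $D$. Matrices of size $N$ act componentwise on $(\RR^n)^N$. The entrywise product is $\circ$, and $\KL$ is the relative entropy.

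\section{The $\mathcal O(n)$-model with general couplings}\label{sec:model}

Write $\mu=\mu_{J,h}$ and $\EE=\EE_\mu$. We introduce the local field, the local energy and the tangential projection,
\[
F_x:=h_x+\sum_yJ_{xy}\sigma_y,\qquad t_x:=\tfrac1n\,\sigma_x\cdot F_x,\qquad P_x:=1-\tfrac1n\sigma_x\sigma_x^T.
\]
The generator is $L=\sum_x(\Delta_x+F_x\cdot\nabla_x)$, and $-\EE[fLf]=\cE(f)$. Differentiation gives
\begin{equation}\label{eq:gradt}
\nabla_zt_y=\tfrac1n\big(\mathbf 1_{y=z}P_yF_y+J_{yz}P_z\sigma_y\big),\qquad
|\nabla t_y|^2\le\frac{|P_yF_y|^2}{n^2}+\frac{K^2}n.
\end{equation}
Given the other spins, $\sigma_x$ has density proportional to $e^{\sigma_x\cdot F_x}$. Since $\Delta_x\sigma_x=-\frac{n-1}n\sigma_x$, an integration by parts in $\sigma_x$ yields
\begin{equation}\label{eq:virial}
\EE|P_xF_x|^2=(n-1)\,\EE t_x,\qquad\text{so that }\EE t_x\ge0.
\end{equation}

We shall often use that a positive definite $S$ satisfies $\langle w,Sw\rangle\ge w_x^2/(S^{-1})_{xx}$. In particular $S_{xx}\ge1/(S^{-1})_{xx}$, so an admissible matrix has $D\succeq1$. This proves $m(J)\ge1-\lambda_{\max}(J)$.

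\begin{lemm}\label{lem:mass}
We have $m(J)\le1$, $|m(J)-m(J')|\le2\|J-J'\|$, and $m(sJ)\ge m(J)$ for $s\in[0,1]$.
\end{lemm}

\begin{proof}
Decrease the scalar $d$ from $+\infty$ until the largest diagonal entry of $(d-J)^{-1}$ equals one. Then $d-J$ is admissible and $\lmin(d-J)\le1$.

If $S=D-J$ is admissible and $\zeta=\|J-J'\|$, then $S\preceq D+\zeta-J'\preceq S+2\zeta$. Thus $D+\zeta-J'$ is admissible for $J'$, and the second claim follows.

Finally, $m(0)=1$. For $s>0$, let $S$ be admissible for $sJ$ with lowest eigenvalue $\ell$. The matrix $S':=(S-(1-s)\ell)/s$ has off-diagonal part $-J$ and satisfies $S'\succeq S$. Hence it is admissible for $J$, and $\lmin(S')=\ell$.
\end{proof}

\section{Renormalized measure and mathematical preliminaries}\label{sec:ren}

\begin{defi}[LSI and AT]\label{def:lsi}
The measure $\mu$ satisfies $\operatorname{LSI}(\rho)$ if $\Ent_\mu(g^2)\le\frac2\rho\cE(g)$ for all smooth $g$. It satisfies $\operatorname{AT}(\Gamma)$ if, for all probability measures $\nu\ll\mu$,
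\[
\KL(\nu|\mu)\le\Gamma\,\mathcal D(\nu|\mu),\qquad
\mathcal D(\nu|\mu):=\sum_x\EE_\nu\KL\big(\nu(\cdot|\sigma_{-x})\,\big|\,\mu(\cdot|\sigma_{-x})\big),
\]
where $\sigma_{-x}$ denotes all spins except $\sigma_x$.
\end{defi}

Under $\operatorname{AT}(\Gamma)$, one step of the heat-bath dynamics contracts relative entropy by the factor $1-1/(\Gamma N)$. By Lemma \ref{lem:single}, each one-spin conditional measure satisfies $\operatorname{LSI}(1/4)$. Therefore $\operatorname{AT}(\Gamma)$ implies $\operatorname{LSI}(1/(4\Gamma))$.

\subsection{Renormalization}
The next statement is a standard consequence of the continuous form of the decomposition in \cite{BB}; see \cite{BBD,CE}. We include the proof.

\begin{prop}\label{prop:ren}
Suppose that the covariance matrix of $\mu_{sJ,h}$ on $\RR^{nN}$ has norm at most $\chi$ for all $s\in[0,1]$ and all $h$. Then every $\mu_{J,h}$ satisfies $\operatorname{AT}(1+3K\chi e^{6K\chi})$.
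\end{prop}

\begin{proof}
Let $B:=J+2K$, so that $0\prec B\preceq3K$. Let $X\sim\nu$, let $Z$ be an independent Brownian motion in $\RR^{nN}$, and put $Y_s:=sBX+B^{1/2}Z_s$. Define $\nu_s$ and $\mu_s$ by reweighting $\nu$ and $\mu$ with
\[
\exp\big(\langle Y_s,\sigma\rangle-\tfrac s2\langle\sigma,B\sigma\rangle\big)
\]
and normalizing. Then $\nu_s$ is the law of $X$ given $(Y_r)_{r\le s}$, and $\mu_s=\mu_{(1-s)J,h+Y_s}$. For $\nu=\mu$, the law of $Y_1$ is the \emph{renormalized measure}, and the product measure $\mu_1$ is the \emph{fluctuation measure}.

Let $u_s$ be the mean of $\nu_s$ minus the mean of $\mu_s$, and let $A_s$ be the covariance of $\mu_s$. In this proof $\mathbf E$ denotes the expectation over $(X,Z)$. The chain rule and Girsanov's theorem give
\[
\KL(\nu|\mu)=\mathbf E\KL(\nu_1|\mu_1)+\tfrac12\int_0^1\mathbf E\langle u_s,Bu_s\rangle\,ds.
\]
The mean of $\nu_s$ is a martingale. By It\^o's formula, the mean of $\mu_s$ has drift $A_sBu_s$. Hence
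\[
\tfrac d{ds}\mathbf E\langle u_s,Bu_s\rangle\ge-2\,\mathbf E\langle Bu_s,A_sBu_s\rangle\ge-6K\chi\,\mathbf E\langle u_s,Bu_s\rangle.
\]
The logarithmic Laplace transform of $\mu_1$ has Hessian at most $\chi$, so $|u_1|^2\le2\chi\KL(\nu_1|\mu_1)$. Altogether,
\[
\KL(\nu|\mu)\le(1+3K\chi e^{6K\chi})\,\mathbf E\KL(\nu_1|\mu_1).
\]
Since $\mu_1$ is a product measure, $\KL(\nu_1|\mu_1)\le\mathcal D(\nu_1|\mu_1)$. The chain rule, applied conditionally on $X_{-x}$ for each $x$, gives $\mathbf E\,\mathcal D(\nu_1|\mu_1)\le\mathcal D(\nu|\mu)$.
\end{proof}

\subsection{Reduction to Schr\"odinger operators}
For each site $x$, let
\[
E_x:=\inf\big\{\cE(g)+\EE[t_xg^2]:\ \EE g^2=1\big\}
\]
be the ground state energy of $-L+t_x$ on $L^2(\mu)$. The following is a variant of the Witten Laplacian bound of Helffer \cite{He,Le}. It differs in that $E_x$ involves the dynamics of all spins, not only that of $\sigma_x$.

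\begin{prop}\label{prop:schr}
We have $\lambda(J,h)\ge\lmin\big(\diag(1+E_x)-J\big)-2/n$.
\end{prop}

\begin{proof}
Let $v_x=\nabla_xf\in\RR^n$. Each sphere has Ricci curvature $1-2/n$. The Hessian of the energy, evaluated on $v$, is $\sum_xt_x|v_x|^2-\langle v,Jv\rangle$. Bochner's formula therefore reads
\[
\EE(Lf)^2=\EE\|\nabla^2f\|_{\rm HS}^2+\EE\sum_x\big(1-\tfrac2n+t_x\big)|v_x|^2-\EE\langle v,Jv\rangle.
\]
By Kato's inequality, $\sum_x\big|\nabla|v_x|\big|^2\le\|\nabla^2f\|_{\rm HS}^2$ almost everywhere. Using $|v_x|$ as a trial function for $E_x$, we obtain
\[
\EE(Lf)^2\ge\EE\big\langle v,\big(\diag(1-\tfrac2n+E_x)-J\big)v\big\rangle.
\]
If $f$ is an eigenfunction for the gap, the left side equals $\lambda(J,h)\,\EE|v|^2$.
\end{proof}

\subsection{An uncertainty principle}
Let $g>0$ be smooth with $\EE g^2=1$, and let $\nu=g^2\mu$. With $\kappa:=(1-\tau)^{-1}(1-1/n)^{-1}\in[1,1+4\tau]$, define
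\begin{equation}\label{eq:hatD}
\begin{gathered}
\widehat D_x:=\kappa\,(1+\EE_\nu t_x)+\tau\big(8K+2\cE(g)\big),\qquad \widehat S:=\widehat D-J,\\
Q_{xy}:=\tfrac1n\EE_\nu\big[(\sigma_x-\EE_\nu\sigma_x)\cdot(\sigma_y-\EE_\nu\sigma_y)\big].
\end{gathered}
\end{equation}
The next bound is a Cram\'er--Rao inequality averaged over the $n$ coordinate directions. Related averaging appears in the local Ward identities of \cite{AS} and, at zero temperature, in the analysis of low-rank semidefinite programs \cite{MMMO}. What matters for us is that a change of measure of bounded energy $\cE(g)$ costs only $\mathcal O(\tau)$.

\begin{prop}\label{prop:CR}
We have $\widehat S\succ0$ and $\widehat S^{-1}\preceq Q$. In particular, $\widehat S$ is admissible. For $g=1$,
\begin{equation}\label{eq:upper}
\lambda(J,h)\le\lmin(\widehat S).
\end{equation}
\end{prop}

\begin{proof}
Fix $w\in\RR^N$ and let $\partial^a:=\sum_yw_y\,e_a\cdot\nabla_y$. Integration by parts gives
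\begin{equation}\label{eq:ibp}
\EE[\partial^a\phi]=\EE[\phi\,\Phi^a],\qquad
\Phi^a:=\sum_yw_y\Big(\big(\tfrac{n-1}n+t_y\big)\sigma_y^a-F_y^a\Big).
\end{equation}
Thus $\EE_\nu[\partial^a\phi]=\EE_\nu[\phi\Psi^a]$ with $\Psi^a:=\Phi^a-2\partial^ag/g$. For $\RR^n$-valued functions write $(\phi,\phi'):=\frac1n\EE_\nu[\phi\cdot\phi']$, with norm $\|\cdot\|$. Then
\[
\|\Psi-\Phi\|^2=\tfrac4n\,\EE\Big|\sum_yw_y\nabla_yg\Big|^2\le4\tau^2\cE(g)|w|^2.
\]
Put $c_{yz}:=\sigma_y\cdot\sigma_z/n$. From \eqref{eq:gradt} and $\tr P_y=n-1$,
\[
\sum_a\partial^a\Phi^a=(n-1)\big\langle w,\big(\diag(\tfrac{n-1}n+t_y)-J\big)w\big\rangle+\sum_{y,z}J_{yz}(1-c_{yz}^2)w_yw_z.
\]
The last sum is at most $2K|w|^2$, because $c_{yz}^2$ is the inner product of the unit vectors $\sigma_y\otimes\sigma_y/n$ and $\sigma_z\otimes\sigma_z/n$. Now $(\Phi,\Psi)=\frac1n\sum_a\EE_\nu\partial^a\Phi^a$, and
\[
\|\Psi\|^2\le(\Phi,\Psi)+\tau\|\Psi\|^2+\tau\cE(g)|w|^2.
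\]
Using $\kappa n/(n-1)\le2$ and $-\kappa J\preceq-J+4\tau K$, we conclude that
\[
\|\Psi\|^2\le\big(\tfrac{n-1}n\big)^2\langle w,\widehat Sw\rangle.
\]
For $u\in\RR^N$, the function $\phi:=\sum_yu_y(\sigma_y-\EE_\nu\sigma_y)$ satisfies $(\phi,\Psi)=\frac{n-1}n\langle u,w\rangle$ and $\|\phi\|^2=\langle u,Qu\rangle$. By Cauchy--Schwarz,
\[
\langle u,w\rangle^2\le\langle u,Qu\rangle\langle w,\widehat Sw\rangle.
\]
The choice $u=w$ gives $\widehat S\succ0$, and $w=\widehat S^{-1}u$ gives $\widehat S^{-1}\preceq Q$. Admissibility follows from $Q_{xx}=1-|\EE_\nu\sigma_x|^2/n\le1$.

For $g=1$, apply the spectral gap inequality to each component of $\phi$ and sum. This gives $\lambda(J,h)\,n\langle u,Qu\rangle\le(n-1)|u|^2$, and hence \eqref{eq:upper}.
\end{proof}

\section{Arbitrary couplings and fields}\label{sec:gen}

In this section and the next, $\widehat D$ and $\widehat S$ are defined with $g=1$, and $\bar t_x:=\EE t_x$.

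\subsection{Lower bound on the spectral gap}
We first evaluate the ground state energies under an a priori LSI.

\begin{prop}\label{prop:semi}
Suppose that $\mu_{J,h}$ satisfies $\operatorname{LSI}(\rho)$ with $\rho\le1$ and $\eta:=1/(\rho^2n)\le1/8$. Then
\[
\bar t_x-\eta(2\bar t_x+K^2)\le E_x\le\bar t_x,\qquad\lambda(J,h)\ge m(J)-CK^2(\eta+\tau).
\]
\end{prop}

\begin{proof}
The trial function $1$ gives $E_x\le\bar t_x$. For the lower bound we use Herbst's argument. Let $T:=nt_x$ and $\Lambda(\theta):=\log\EE e^{-\theta T}$ for $0\le\theta\le1/2$. Let $\EE_\theta$ be the expectation under the measure proportional to $e^{-\theta T}\mu$.

Under this measure, the field acting on $\sigma_x$ is $(1-\theta)F_x$. So \eqref{eq:virial} gives
\[
\EE_\theta|P_xF_x|^2=\frac{n-1}{n(1-\theta)}\,\EE_\theta T\le2n\bar t_x,
\]
where we used that $\EE_\theta T$ decreases in $\theta$. By \eqref{eq:gradt} and the LSI for $e^{-\theta T/2}$,
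\[
\theta\Lambda'-\Lambda\le\frac{\theta^2}{2\rho}\,\EE_\theta|\nabla T|^2\le\frac{\theta^2n}{2\rho}(2\bar t_x+K^2).
\]
Integration yields $\Lambda(\theta)\le-\theta n\bar t_x+\frac{\theta^2n}{2\rho}(2\bar t_x+K^2)$. If $\EE g^2=1$, the entropy inequality and the LSI give
\[
-\theta\,\EE[g^2T]\le\tfrac2\rho\cE(g)+\Lambda(\theta).
\]
Choosing $\theta=2/(\rho n)\le1/2$ proves the lower bound on $E_x$.

Let $\alpha:=(1-2\eta)/\kappa$, so that $\alpha>0$ and $0\le1-\alpha\le2\eta+4\tau$. By \eqref{eq:hatD}, we have $1+E_x\ge\alpha\widehat D_x-8\tau K-\eta K^2$. Hence
\[
\diag(1+E_x)-J\succeq\alpha\widehat S-(1-\alpha)K-8\tau K-\eta K^2.
\]
Since $\widehat S$ is admissible, $\widehat S\succeq m(J)$. Now apply Proposition \ref{prop:schr} and $m(J)\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:1}, lower bound and functional inequalities]
We may assume $m(J)\ge\eps$, since otherwise the lower bound is trivial. Let $\gamma(s):=\inf_h\lambda(sJ,h)$. Changing $s$ by $\delta$ changes the density of $\mu_{sJ,h}$ by a factor between $e^{-KnN|\delta|}$ and $e^{KnN|\delta|}$, whatever $h$ is. Thus $\gamma$ is continuous.

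For $s=0$ the measure is a product and satisfies $\operatorname{LSI}(1/4)$. Proposition \ref{prop:semi} then gives $\gamma(0)\ge3/4$, provided the constant in $n\ge e^{CK/\eps}$ is large enough.

Suppose that $\gamma\ge\eps/2$ on $[0,s]$. Testing with linear functions shows that all $\mu_{s'J,h}$ with $s'\le s$ have covariance at most $2/\eps$. By Proposition \ref{prop:ren}, every $\mu_{sJ,h}$ satisfies $\operatorname{AT}(e^{C_1K/\eps})$ and $\operatorname{LSI}(e^{-C_1K/\eps})$, with $C_1$ absolute. Proposition \ref{prop:semi} and Lemma \ref{lem:mass} now give
\[
\gamma(s)\ge m(sJ)-CK^2\big(e^{2C_1K/\eps}/n+\tau\big)\ge m(J)-\eps/4\ge3\eps/4.
\]
By continuity, $\gamma\ge\eps/2$ on all of $[0,1]$. The conclusions above therefore hold at $s=1$.
\end{proof}

\subsection{Upper bound on the spectral gap}
When the gap is open, the uncertainty principle is almost saturated at sites without magnetization.

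\begin{lemm}\label{lem:sat}
Suppose that all $h_y$ are multiples of $e_1$, that $\lambda(J,h)\ge\eps$ with $\eps\in(0,1)$, and that $\EE\sigma_x=0$. Then
\[
(\widehat S^{-1})_{xx}\ge1-CK\tau/\eps^2.
\]
\end{lemm}

\begin{proof}
Let $w:=\widehat S^{-1}\delta_x$. By \eqref{eq:upper}, $|w|\le1/\eps$. Since $\widehat Dw=\delta_x+Jw$, also $|\widehat Dw|\le2K/\eps$. For $a\ge2$, the function $\Phi^a$ of \eqref{eq:ibp} equals $\sigma_x^a+R^a$, where
\[
R^a:=\sum_yw_yr_y\sigma_y^a,\qquad r_y:=\tfrac{n-1}n+t_y-\widehat D_y.
\]
Taking $\phi=\sigma_x^a$ in \eqref{eq:ibp}, we find
\begin{equation}\label{eq:sat}
\EE(\sigma_x^a)^2+\EE[\sigma_x^aR^a]=w_x\,\EE(P_x)_{aa}\le w_x.
\end{equation}
The measure is invariant under orthogonal maps fixing $e_1$, and $\EE(\sigma_x^1)^2\le1/\eps$ by the spectral gap. Hence $\EE R^a=0$ and
\[
1-\tfrac1{\eps(n-1)}\le\EE(\sigma_x^a)^2\le2.
\]
By \eqref{eq:gradt},
\[
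|\nabla R^a|^2\le3\sum_yw_y^2\Big(r_y^2+(\sigma_y^a)^2\Big(\frac{|P_yF_y|^2}{n^2}+\frac{K^2}n\Big)\Big).
\]
The expectation does not depend on $a\ge2$. Averaging over $a$, we may thus replace $(\sigma_y^a)^2$ by $2$. From \eqref{eq:hatD} we get $|\EE r_y|\le C\tau(\widehat D_y+K)$. From \eqref{eq:gradt}, \eqref{eq:virial} and the gap we get $\Var(r_y)\le(\bar t_y+K^2)/(\eps n)$. Since $0\le\bar t_y\le\widehat D_y$,
\[
\EE(R^a)^2\le\tfrac1\eps\,\EE|\nabla R^a|^2\le\frac C{\eps^2n}\sum_yw_y^2(\widehat D_y+K)^2\le\frac{CK^2}{\eps^4n}.
\]
Inserting this into \eqref{eq:sat} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:1}, upper bound]
Suppose that $\lambda(J,h)\ge m(J)+\eps$ for all $h$. Choose an admissible $S^0$ with $\lmin(S^0)<m(J)+\eps/4$, and write $S':=S^0+\eps/2=D'-J$. We shall find a field for which $\widehat S=S'$, which contradicts \eqref{eq:upper}.

Applying Jensen's inequality to the concave increasing function $r\mapsto r/(1+\eps r/2)$ and the spectral measure of $(S^0)^{-1}$ in $\delta_x$, we obtain
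\begin{equation}\label{eq:slack}
(S'^{-1})_{xx}\le(1+\eps/2)^{-1}\qquad\text{for all }x.
\end{equation}
The fields parallel to $e_1$ generate an exponential family. Its mean map is a diffeomorphism onto the interior of the convex hull of the support. So each $p\in(-1,1)^N$ determines a unique such field, continuous in $p$, for which $\EE\sigma_x=\sqrt n\,p_xe_1$. By Proposition \ref{prop:CR},
\[
\widehat D_x(p)\ge1/Q_{xx}=1/(1-p_x^2).
\]
Choose $p_*\in(0,1)$ with $1/(1-p_*^2)>\max_xD'_x$. By Brouwer's theorem, the map sending $p$ to the projection of $(p_x-\widehat D_x(p)+D'_x)_x$ onto $[0,p_*]^N$ has a fixed point.

At this fixed point no coordinate equals $p_*$. Moreover $\widehat D_x\ge D'_x$ for all $x$, with equality if $p_x>0$. Thus $\widehat S\succeq S'$. If some $p_x$ vanished, Lemma \ref{lem:sat} would contradict \eqref{eq:slack}, because $n\ge e^{CK/\eps}$. Hence $\widehat S=S'$.
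\end{proof}

\section{Ferromagnetic models}\label{sec:ferro}

For $q\in(0,\infty)^N$, the function $D\mapsto\sum_xq_xD_x-\log\det(D-J)$ is strictly convex on $\{D\succ J\}$. It tends to infinity at the boundary and at infinity. Hence there is a unique positive definite $S(q)=D(q)-J$ whose inverse $G$ has diagonal $q$. Along a path in $q$,
\[
\dot q=-(G\circ G)\dot D,
\]
and $G\circ G\succ0$. So $S(q)$ is smooth in $(q,J)$. The admissible matrices are the $S(q)$ with all $q_x\le1$, and $S_*=S(\mathbf1)$.

A positive definite matrix with nonpositive off-diagonal entries is called a \emph{Stieltjes matrix}. Its inverse has nonnegative entries. We use the symmetric case of a theorem of Chen \cite{Ch}: \emph{if $G^{-1}$ is a Stieltjes matrix, then so is $(G\circ G)^{-1}$.}

\subsection{Zero magnetic field}

\begin{prop}\label{prop:mono}
If all $J_{xy}\ge0$, then $\lmin(S(q))$ is nonincreasing in each $q_x$.
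\end{prop}

\begin{proof}
By continuity we may assume $J_{xy}>0$ for all $x\ne y$. Then the lowest eigenvalue $\ell$ of $S=S(q)$ is simple and has a positive unit eigenvector $u$. Its derivative along a path is
\[
\dot\ell=\langle u,\dot Du\rangle=-\big\langle(G\circ G)^{-1}(u\circ u),\dot q\big\rangle.
\]
For $s>0$, consider the bordered matrix
\[
\widetilde G:=\begin{pmatrix}G&u\\u^T&\ell+s\end{pmatrix},\qquad
\widetilde G^{-1}=\begin{pmatrix}S+\ell^2uu^T/s&-\ell u/s\\-\ell u^T/s&1/s\end{pmatrix}.
\]
For large $s$, $\widetilde G^{-1}$ is a Stieltjes matrix, and hence so is $(\widetilde G\circ\widetilde G)^{-1}$. The off-diagonal part of the last column of the latter is a negative multiple of $(G\circ G)^{-1}(u\circ u)$. This vector therefore has nonnegative entries.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:2}, first part]
Proposition \ref{prop:mono} gives $m(J)=\lmin(S_*)$, and Theorem \ref{theo:1} gives $\lambda(J,0)\ge m(J)-\eps$.

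For the upper bound we may assume $\lambda(J,0)\ge\eps$. Lemma \ref{lem:sat} then applies at every site, so $\widehat S=S(q)$ with all $q_x\ge1-\eta$, where $\eta=CK\tau/\eps^2$. The matrix $(1-\eta)S((1-\eta)\mathbf1)$ is the matrix $S_*$ for the couplings $(1-\eta)J$. By \eqref{eq:upper}, Proposition \ref{prop:mono} and Lemma \ref{lem:mass},
\[
\lambda(J,0)\le\frac{m((1-\eta)J)}{1-\eta}\le\frac{m(J)+2\eta K}{1-\eta}\le m(J)+\eps.\qedhere
\]
\end{proof}

\subsection{The tree threshold}
We compare admissible matrices with a Gaussian version of the Bethe Hessian \cite{SKZ}.

\begin{prop}\label{prop:bethe}
If all $J_{xy}\ge0$, then
\[
m(J)\ge1-\max_x\sum_y\frac{\psi(J_{xy})}{1+\psi(J_{xy})}.
\]
\end{prop}

\begin{proof}
We may assume that the right side is positive. Let $S=D-J$ be admissible, with inverse $G$ and $q_x=G_{xx}\le1$. Put $\widetilde J_{xy}:=J_{xy}\sqrt{q_xq_y}$ and $\psi_{xy}:=\psi(\widetilde J_{xy})$.

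For $x\ne y$, the inverse of the block of $G$ on $\{x,y\}$ is a Schur complement of $S$. Since $S$ is a Stieltjes matrix, its off-diagonal entry is at most $-J_{xy}$. In terms of $r:=G_{xy}/\sqrt{q_xq_y}$, this says $r/(1-r^2)\ge\widetilde J_{xy}$, that is, $r\ge\psi_{xy}$. The diagonal of $SG=1$ now gives
\[
q_xD_x=1+\sum_yJ_{xy}G_{xy}\ge1+\sum_y\widetilde J_{xy}\psi_{xy}.
\]
For $z_x=\sqrt{q_x}\,\xi_x$, we use $2\xi_x\xi_y\le\xi_x^2+\xi_y^2$ to obtain
\[
\langle z,Sz\rangle\ge\sum_x\xi_x^2\Big(1-\sum_y\widetilde J_{xy}(1-\psi_{xy})\Big)
=\sum_x\xi_x^2\Big(1-\sum_y\frac{\psi_{xy}}{1+\psi_{xy}}\Big).
\]
Finally, $\psi_{xy}\le\psi(J_{xy})$ and $|\xi|\ge|z|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:2}, second part]
Write $\psi=\psi(b)$. Proposition \ref{prop:bethe} gives the lower bound on $\inf m(J)$, and $(\Delta-1)\psi<1$ is equivalent to $b<b_\Delta$. The LSI follows from Theorem \ref{theo:1}, since $\|J\|\le b\Delta$.

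For the upper bound, let $b<b_\Delta$ and $d:=1+\Delta\psi^2/(1-\psi^2)$. Then
\[
d-b\Delta=\frac{1-(\Delta-1)\psi}{1+\psi}>0.
\]
On the $\Delta$-regular tree with adjacency operator $A$, direct substitution shows that $d-bA$ has the inverse kernel $\psi^{\operatorname{dist}(x,y)}$, whose diagonal is one. For $\zeta>0$, the diagonal of $(d+\zeta-bA)^{-1}$ is therefore less than one.

The Neumann series of this inverse converges uniformly over all $\Delta$-regular graphs. On a finite such graph of large girth, its first terms have the same diagonal as on the tree. Hence $d+\zeta-bA$ is admissible there, and $m(bA)\le d-b\Delta+\zeta$. Now let $\zeta\downarrow0$. The case $b\ge b_\Delta$ follows from Lemma \ref{lem:mass} by comparison with $b'\uparrow b_\Delta$.
\end{proof}

\section{The Sherrington--Kirkpatrick model, Proof of Theorem \ref{theo:3}}\label{sec:SK}

In this section $h=0$. We now apply the uncertainty principle to the ground states themselves, so that no a priori LSI is needed.

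Let $g$ be invariant under $\mathcal O(n)$ with $\cE(g)\le6K$, and use the notation \eqref{eq:hatD}. Then $\EE_\nu\sigma_y=0$, $Q_{yy}=1$ and $\sum_y\EE_\nu t_y=\tr(JQ)$. As $|\tr(JQ)|\le KN$, we get
\[
\tr\widehat D\le CKN,\qquad|\tr\widehat D-N-\tr(JQ)|\le C\tau KN.
\]
For any diagonal $D$ with $S=D-J\succ0$, Proposition \ref{prop:CR} therefore gives
\begin{equation}\label{eq:trace}
\tr(S\widehat S^{-1})\le\tr(SQ)\le N-\tr(\widehat D-D)+C\tau KN.
\end{equation}

\subsection{Lower bound on the spectral gap}
The lower bound is a deterministic statement about couplings with a delocalized Green function.

\begin{prop}\label{prop:deloc}
Let $D$ be diagonal with $\|D\|\le K$ and $S:=D-J\succeq m_*>0$. Suppose that $G:=S^{-1}$ satisfies, for all $x$,
\[
|G_{xx}-1|\le\eta\le\tfrac12,\qquad N\sum_{y\ne x}G_{xy}^4\le\Lambda^2.
\]
Then $\lambda(J,0)\ge m_*-CK^3(\Lambda+1/m_*)\,\zeta$, where $\zeta:=(\eta+\tau)^{1/4}$.
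\end{prop}

\begin{proof}
By Proposition \ref{prop:schr} and $m_*\le2K$, it suffices to show for each $x$ that
\begin{equation}\label{eq:goal}
1+E_x\ge D_x-CK^3(\Lambda+1/m_*)\zeta.
\end{equation}
Let $g$ be the normalized ground state of $-L+t_x$. It is smooth, positive and unique, hence invariant under $\mathcal O(n)$. We have $E_x=\cE(g)+\EE_\nu t_x$.

Since $\widehat D_x\ge1$, we get $1+\EE_\nu t_x\ge-\tau(8K+2\cE(g))$, and so $1+E_x\ge\cE(g)/2-2K$. This proves \eqref{eq:goal} if $\cE(g)\ge6K$. From now on $\cE(g)\le6K$.

\emph{Step 1: $\widehat D$ exceeds $D$ at few sites.} Put $M:=\widehat D-D=\widehat S-S$. Since $\sum_y|M_y|\le CKN$,
\[
\tr(G\widehat S)=N+\sum_yG_{yy}M_y\le N+\tr M+C\eta KN.
\]
Adding \eqref{eq:trace}, the terms $\tr M$ cancel:
\[
\tr(GM\widehat S^{-1}M)=\tr(G\widehat S)+\tr(S\widehat S^{-1})-2N\le CK\zeta^4N.
\]
We have $G\succeq1/(2K)$ and $(\widehat S^{-1})_{yy}\ge1/\widehat D_y$. Hence $\sum_yM_y^2/\widehat D_y\le CK^2\zeta^4N$. If $M_y>\zeta$, then
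\[
\frac{M_y^2}{\widehat D_y}\ge\frac{M_y^2}{K+M_y}\ge\frac{\zeta^2}{2K}.
\]
So the set $\mathcal B:=\{y\ne x:\ M_y>\zeta\}$ has at most $CK^3\zeta^2N$ elements.

\emph{Step 2: the site $x$.} Let $w:=G\delta_x$. Let $w_{\mathcal B}$ be its restriction to $\mathcal B$, and put $w':=w-w_{\mathcal B}$. Then
\[
|w_{\mathcal B}|^2\le\Lambda(|\mathcal B|/N)^{1/2}\le CK^{3/2}\Lambda\zeta,\qquad|w|^2\le G_{xx}/m_*\le2/m_*.
\]
Since $Sw=\delta_x$ and $x\notin\mathcal B$, we have $\langle w',Sw'\rangle=w_x+\langle w_{\mathcal B},Sw_{\mathcal B}\rangle$. The admissibility of $\widehat S$ now gives
\[
w_x^2\le\langle w',\widehat Sw'\rangle\le w_x+2K|w_{\mathcal B}|^2+M_xw_x^2+\zeta|w|^2.
\]
As $|w_x-1|\le\eta$, it follows that $M_x\ge-CK^3(\Lambda+1/m_*)\zeta$. Finally,
\[
1+E_x\ge1+\EE_\nu t_x\ge(D_x+M_x-20\tau K)/\kappa,
\]
which proves \eqref{eq:goal}.
\end{proof}

For the SK model, write $J$ as the off-diagonal part of $bW$, where $W$ is a GOE matrix with off-diagonal variance $1/N$. For $d>2b$ let $S_d:=d-bW$, so that $S_d=D_d-J$ with $\|D_d-d\|\to0$. By Lemma \ref{lem:goe}, the diagonal entries of $S_d^{-1}$ converge uniformly to
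\[
s(d):=\frac{d-\sqrt{d^2-4b^2}}{2b^2}.
\]
For $b<1$ take $d=1+b^2$. Then $s(d)=1$ and $\lmin(S_d)\to(1-b)^2$. Proposition \ref{prop:deloc} applies with $K=3$, $m_*=\lmin(S_d)$, $\Lambda=4/m_*^2$ and $\eta\to0$. Hence, with probability tending to one,
\[
\lambda(J,0)\ge(1-b)^2-C(1-b)^{-4}n^{-1/8}.
\]
This proves the first claim of Theorem \ref{theo:3} and the lower bound in the second.

\subsection{Upper bound on the spectral gap}
Let $b>0$, $K=2b+1$, $g=1$ and $\hat d:=\tr\widehat D/N$. Below, $o(1)$ tends to zero in probability as $N\to\infty$. Put $d_b:=1+b^2$ for $b<1$ and $d_b:=2b$ for $b\ge1$. Fix $d>d_b$, so that $s(d)<1$.

Every pair of positive definite matrices satisfies $\tr(S_d\widehat S^{-1})+\tr(S_d^{-1}\widehat S)\ge2N$. We bound the first trace by \eqref{eq:trace}. Since $\widehat D\succeq0$ and $\hat d\le CK$, the second trace is $N\big(1+s(d)(\hat d-d)+o(1)\big)$. Therefore
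\[
(1-s(d))(\hat d-d)\le C\tau K+o(1).
\]
Fix $\zeta\in(0,1)$, and let $\Pi$ be the spectral projection of $W$ onto $[2-\zeta,\infty)$. By Lemma \ref{lem:goe}, its diagonal entries converge uniformly to a positive constant. Hence \eqref{eq:upper} gives
\[
\lambda(J,0)\le\frac{\tr(\widehat S\Pi)}{\tr\Pi}\le\hat d-b(2-\zeta)+o(1)\le d-2b+b\zeta+\frac{C\tau K}{1-s(d)}+o(1).
\]
Choose $d$ close to $d_b$ and $\zeta$ small, and then $n$ large. Since $d_b-2b=(1-b)_+^2$, this completes the proof of Theorem \ref{theo:3}.\qed

\appendix

\section{A single spin in a magnetic field}

A field-independent LSI on the sphere was proved in \cite{ZQM}. We need its dependence on $n$, which we obtain from the transport argument of \cite{Co}.

\begin{lemm}\label{lem:single}
For $n\ge6$ and every $F\in\RR^n$, the probability measure proportional to $e^{F\cdot\sigma}dS(\sigma)$ on the sphere of radius $\sqrt n$ satisfies $\operatorname{LSI}(1/4)$.
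\end{lemm}

\begin{proof}
By scaling, it suffices to prove $\operatorname{LSI}(k/2)$ on the unit sphere, where $k:=n-3$. Write $\sigma=(z,\sqrt{1-z^2}\,\omega)$, with the first axis along $F$. Then $\omega$ is uniform on $\mathbb S^{n-2}$ and independent of $z$, and it satisfies $\operatorname{LSI}(k)$ by the Bakry--\'Emery criterion. Moreover,
\[
|\nabla f|^2\ge(1-z^2)(\partial_zf)^2+|\nabla_\omega f|^2.
\]
By tensorization, it remains to treat the law $\pi=e^{-V}dz$ of $z$. Here $V(z)$ equals $-\frac k2\log(1-z^2)$ plus an affine function.

Let $e^\phi\pi$ be a probability measure, and let $T$ be the increasing map that sends it to $\pi$. Then $\phi=V-V(T)+\log T'\le V-V(T)+T'-1$. Integrating by parts,
\[
\int\phi\,e^\phi d\pi\le\int\big(\phi'(z)(z-T)-\mathcal V(T,z)\big)e^\phi d\pi,
\]
where $\mathcal V(T,z):=V(T)-V(z)-V'(z)(T-z)$ does not depend on the affine part of $V$. The function $\ell(r):=r-1-\log r$ satisfies $\ell(r)\ge(r-1)^2/(2\max(r,1))$. Therefore
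\[
\mathcal V(T,z)=\frac k2\Big(\ell\Big(\frac{1-T}{1-z}\Big)+\ell\Big(\frac{1+T}{1+z}\Big)\Big)\ge\frac k4\,\frac{(T-z)^2}{1-z^2}.
\]
Optimizing over $T-z$ gives $\int\phi\,e^\phi d\pi\le\frac1k\int(1-z^2)\phi'^2e^\phi d\pi$, as required.
\end{proof}

\section{Asymptotic properties of the GOE}

We use that the spectral distribution of $W$ converges to the semicircle law on $[-2,2]$, that its extreme eigenvalues converge to $\pm2$, and that its law is invariant under orthogonal conjugation \cite{AGZ}.

\begin{lemm}\label{lem:goe}
Let $\phi$ be bounded and piecewise continuous on a neighbourhood of $[-2,2]$. Then $\phi(W)_{xx}$ converges in probability, uniformly in $x$, to the integral of $\phi$ against the semicircle law. With probability tending to one,
\[
\max_xN\sum_{y\ne x}\phi(W)_{xy}^4\le16\,\|\phi(W)\|^4.
\]
\end{lemm}

\begin{proof}
Given the eigenvalues, $\phi(W)_{xx}$ is a bounded quadratic form in a uniform unit vector, with mean $\tr\phi(W)/N$. Concentration on the sphere and a union bound prove the first claim.

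By invariance under the orthogonal maps fixing $\delta_x$, the vector $(\phi(W)_{xy})_{y\ne x}$ has a uniformly distributed direction. Its length is at most $\|\phi(W)\|$. Represent the direction as $Z/|Z|$, with $Z$ standard Gaussian in $\RR^{N-1}$. Markov's inequality with fourth central moments shows that $\sum_yZ_y^4\le4N$ and $|Z|^2\ge N/2$ with probability $1-\mathcal O(N^{-2})$. A union bound over $x$ finishes the proof.
\end{proof}

\end{document}
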